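\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{st}{Statement}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Defin}{Definition}[section]
\newenvironment{demo}{{\bf Proof: }}{\hfill $\diamond$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sh}{\mathsf{s}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\gy}{gy}

\begin{document}

\title{\Large On Torsion of Morse-Smale Diffeomorphisms\\ and the Palis-Pugh Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We assign to a Morse-Smale diffeomorphism of a closed manifold a family of Reidemeister torsions indexed by roots of unity. It plays the part of the rotation number in all dimensions. We prove that the torsions do not change along a generic arc of diffeomorphisms on which the periods are bounded, whatever cycles or tangencies occur on it. As a consequence, on every closed manifold of dimension $n\geq 2$, an isotopy class containing one Morse-Smale diffeomorphism contains infinitely many such that no two of them are joined by a generic arc with finitely many bifurcations. For generic arcs this answers a question of J.~Palis and C.~Pugh in the negative on every manifold, including all the spheres. The proof expresses the $p$-adic logarithm of the change of torsion through gyration numbers of closed pseudo-orbits.
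\end{abstract}

\sloppy

\section{Introduction and The Statement of Results}

Morse-Smale systems go back to the rough flows of A.~Andronov and L.~Pontryagin, and by the theorem of J.~Palis and S.~Smale they are structurally stable in every dimension. So they form an open set, divided into open classes of topological conjugacy. The qualitative theory asks two questions about these classes: how to list them, and how to pass from one to another.

For diffeomorphisms of orientable three-manifolds the first question was answered by Ch.~Bonatti, V.~Grines and O.~Pochinka~\cite{BGP}. For $n\geq 4$, V.~Grines, E.~Gurevich, O.~Pochinka and D.~Malyshev~\cite{GGPM} studied the class $G(S^n)$ of orientation preserving Morse-Smale diffeomorphisms of the sphere without heteroclinic intersections, and classified it by colored trees with automorphisms. One may hope that every orientation preserving Morse-Smale diffeomorphism of the sphere is obtained from one of these models by finitely many standard bifurcations.

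This is a case of the second question, known as Problem~33 of the list of J.~Palis and C.~Pugh~\cite{PP}: can two Morse-Smale systems be joined by an arc with a finite, or at most countable, number of bifurcations? For flows S.~Newhouse and M.~Peixoto~\cite{NP} proved that finitely many generic bifurcations always suffice. For isotopic diffeomorphisms there are obstructions, the first of which is the rotation number on the circle. Further obstructions to simple arcs, and to the stable arcs of S.~Newhouse, J.~Palis and F.~Takens~\cite{NPT}, were found by S.~Matsumoto~\cite{Ma} by means of the fundamental group and by P.~Blanchard~\cite{Bl} on surfaces. Components of stable connectivity of gradient-like diffeomorphisms were described by E.~Nozdrinova and O.~Pochinka on $S^2$~\cite{NoPo} and, together with D.~Baranov, for non-trivial isotopy classes on the torus~\cite{BNP} (see the review~\cite{MNP} for further references). The known obstructions rely on low dimension, on the fundamental group, or on restrictions on invariant manifolds along the arc. As far as we know, it remained open whether any two isotopic Morse-Smale diffeomorphisms of $S^n$, $n\geq 4$, are joined by a generic arc with finitely many bifurcations.

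In this paper we construct an obstruction which works on every manifold. To define it we need some notation.

Let $M$ be a smooth closed connected $n$-manifold. All diffeomorphisms are $C^\infty$, and their space has the $C^\infty$ topology. Denote by $\cH(M)$ the open set of diffeomorphisms whose chain recurrent set\footnote{An $\varepsilon$-pseudo-orbit is a sequence $x_i$ with $d(f(x_i),x_{i+1})\leq\varepsilon$. A point is chain recurrent if it lies on a closed $\varepsilon$-pseudo-orbit for every $\varepsilon>0$. The set of such points depends on $f$ upper semicontinuously.} consists of finitely many hyperbolic periodic orbits. It contains all Morse-Smale diffeomorphisms. The periodic orbits $O_1,O_2,\dots$ of $f\in\cH(M)$ can be numbered so that for each $j$ some compact set $N$ with $f(N)\subset\Int N$ contains $O_1,\dots,O_j$ and no other periodic orbit (see~\cite[Chapters~2,~3]{Sh}). Call such a numbering {\it admissible}.

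Let $m_j$ be the period of $O_j$ and $u_j=\dim W^u_{O_j}$ be its index. Let $\nu_j$ be its {\it orientation type}, equal to $+1$ or $-1$ according as $f^{m_j}$ preserves or reverses an orientation of $W^u_{O_j}$. The set $V_j=W^s_{O_1}\cup\dots\cup W^s_{O_j}$ is open and invariant, and $W^s_{O_j}=V_j\setminus V_{j-1}$ is a closed submanifold of it. By the Thom isomorphism, $H_*(V_j,V_{j-1};\Z)$ is concentrated in degree $u_j$ and equals $\Z[T]/(T^{m_j}-\nu_j)$, where $T=f_*$. It is generated over $\Z[T]$ by the class $e_j$ of a small unstable disk at a point of $O_j$.

For a root of unity $\zeta$ we mark by the subscript $\zeta$ the generalized $\zeta$-eigenspace in complex homology, and also the component of a class in this eigenspace. The exact sequences of the pairs $(V_j,V_{j-1})$ give an isomorphism of determinant lines\footnote{For a finite-dimensional graded vector space put $\det H=\bigotimes_i(\bigwedge^{\rm top}H_i)^{(-1)^i}$, so that $\det 0=\CC$. A long exact sequence $\dots\to H'_i\to H_i\to H''_i\to H'_{i-1}\to\dots$ identifies $\det H$ with $\det H'\otimes\det H''$, and for a chain complex $C$ one has $\det C\cong\det H(C)$; see~\cite{KM,Mi}. Signs will play no role.}
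\begin{equation}\label{detiso}
\det H_*(M)_\zeta\cong\bigotimes_j\det H_*(V_j,V_{j-1})_\zeta .
\end{equation}
Let $U\subset\CC^*$ be the group generated by the roots of unity and the number $2$.

\begin{Defin}
The torsion of $f\in\cH(M)$ at $\zeta$ is the non-zero element
$$\tau_\zeta(f)=\bigotimes_{j:\ \zeta^{m_j}=\nu_j}\big((e_j)_\zeta\big)^{(-1)^{u_j}}\in\det H_*(M)_\zeta ,$$
considered up to multiplication by elements of $U$.
\end{Defin}

Another choice of the disk replaces $e_j$ by $\pm T^ie_j$ and does not change the torsion. The line $\det H_*(M)_\zeta$ depends only on the homotopy class of $f$, so the torsions of isotopic diffeomorphisms can be compared.

An {\it arc} is a continuous path $f_t$, $t\in[0,1]$, of diffeomorphisms. A parameter is a {\it bifurcation value} if it has no neighborhood in which all $f_t$ are topologically conjugate.

\begin{Defin}
An arc is tame if
\begin{enumerate}
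\item[$1)$] the periods of the periodic points of all $f_t$ are bounded by one constant;
\item[$2)$] each $f_t$ has finitely many periodic orbits, and each orbit has at most one multiplier, counted with multiplicity, on the unit circle;
\item[$3)$] for a dense set of $t$ all periodic orbits of $f_t$ are hyperbolic.
\end{enumerate}
\end{Defin}

Nothing is assumed here about invariant manifolds, cycles or non-periodic recurrence.

\begin{Th}\label{main}
If $f_0,f_1\in\cH(M)$ are joined by a tame arc, then $\tau_\zeta(f_0)=\tau_\zeta(f_1)$ for every $\zeta$ and any admissible numberings.
\end{Th}

In particular, the torsion does not depend on the numbering.

Call a smooth arc {\it generic} if each $f_t$ has at most one non-hyperbolic periodic orbit, and this orbit undergoes a non-degenerate, generically unfolded saddle-node, flip or Hopf bifurcation. In the last case we require that the multipliers be not roots of unity and that the rotation number on the newborn invariant circles be non-constant. Generic arcs are residual among smooth arcs with given Morse-Smale ends (see~\cite{Br,NPT}).

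\begin{Cor}\label{gen}
Let $f_0,f_1$ be isotopic Morse-Smale diffeomorphisms with $\tau_\zeta(f_0)\neq\tau_\zeta(f_1)$ for some $\zeta$. Then every generic arc joining them
\begin{enumerate}
\item[$1)$] has periodic orbits of arbitrarily large periods;
\item[$2)$] has infinitely many bifurcation values;
\item[$3)$] contains a diffeomorphism with an infinite chain recurrent set.
\end{enumerate}
Moreover, every arc joining them, generic or not, contains a diffeomorphism in every neighborhood of which the periods are unbounded.
\end{Cor}

The next result shows that the obstruction is always present.

\begin{Th}\label{real}
Let $f$ be a Morse-Smale diffeomorphism of a closed manifold of dimension $n\geq 2$. For every irreducible fraction $a/m\in(0,\frac12)$ with odd $m$ there is a Morse-Smale diffeomorphism $f_{a/m}$, isotopic and arbitrarily $C^0$-close to $f$, such that $f$ and all $f_{a/m}$ have pairwise different families of torsions. Hence no two of them are joined by a generic arc with finitely many bifurcations.
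\end{Th}

For an orientation preserving diffeomorphism of $S^n$ we trivialize $\det H_*(S^n)_1$ by the classes of a point and of the sphere. Then all the torsions belong to $\CC^*/U$.

\begin{Th}\label{sphere}
$1)$ If $f\in G(S^n)$, $n\geq 4$, then $\tau_\zeta(f)=1$ for all $\zeta$, while $\tau_1(f_{a/m})=m$. So no generic arc with finitely many bifurcations joins $f_{a/m}$ to the class $G(S^n)$.

$2)$ Let $R,R'\in SO(2d)$ generate free actions of groups of odd order greater than one on $S^{2d-1}$. Let $\xi,\xi'$ be the time-one maps of Morse-Smale gradient flows lifted from the two lens spaces. If $R\xi$ and $R'\xi'$ are joined by a tame arc, then $R$ and $R'$ are conjugate in $O(2d)$.
\end{Th}

Let us state the limits of these results. Some condition on multipliers is necessary: a single degenerate resonant Hopf bifurcation can change the torsion (see Section~\ref{ex}). Generic arcs with countably many bifurcations are excluded by Corollary~\ref{gen} as long as their periods are bounded or their chain recurrent sets are finite, but we do not exclude them in general. We also do not claim that equality of torsions is sufficient for the existence of a tame arc.

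The modules $\Z[T]/(T^m-\nu)$ were used by M.~Shub and D.~Sullivan~\cite{SS} and by J.~Franks and M.~Shub~\cite{FS} to decide whether an isotopy class contains a Morse-Smale diffeomorphism. The torsion is a one-parameter counterpart of their obstruction. Diffeomorphisms inside a tame arc need not have a filtration by periodic orbits, so Theorem~\ref{main} cannot be proved by following one. We use instead the gyration numbers of M.~Boyle and W.~Krieger~\cite{BK} and the polynomial cocycle built from them by K.~Kim, F.~Roush and J.~Wagoner~\cite{KRW} for subshifts of finite type. We turn this cocycle into a $p$-adic determinant for simplicial approximations of $f_t$ and show that its variation is concentrated near periodic points.

The paper is organized as follows. Section~\ref{aux} collects the auxiliary results, and Section~\ref{proof} deduces Theorem~\ref{main} and Corollary~\ref{gen} from them. Two lemmas which need a separate technique are proved in Section~\ref{facts}. Theorems~\ref{real} and~\ref{sphere} are proved in Section~\ref{ex}, which can be read right after this introduction.

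\section{Auxiliary results}\label{aux}

\subsection{Blocks and their filtrations}

Fix a triangulation of $M$. A {\it simplex} will mean an open simplex of one of its iterated barycentric subdivisions, and a {\it polyhedral set} is a union of simplices of one subdivision.

\begin{Defin}
A locally closed polyhedral set $B$ is a block for a continuous map $f:M\to M$ if
$$f(\overline B\setminus B)\cap\overline B=\emptyset,\qquad f(\overline B)\cap\overline{B\setminus\Int B}=\emptyset .$$
The block is transient if $f(\overline B)\cap\overline B=\emptyset$. A relatively closed polyhedral set $N\subset B$ is trapping if $f(\overline N)\cap\overline{B\setminus N}=\emptyset$. A filtration of $B$ is a sequence of trapping sets $\emptyset=N_0\subset\dots\subset N_s=B$, and the sets $N_j\setminus N_{j-1}$ are its pieces.
\end{Defin}

All these conditions survive $C^0$-small perturbations of $f$. The manifold $M$ is a block. A trapping set $N$ and its complement $Q=B\setminus N$ are blocks, because
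$$\overline N\setminus N\subset\overline B\setminus B,\qquad N\setminus\Int N\subset(B\setminus\Int B)\cup\overline Q,$$
$$\overline Q\setminus Q\subset(\overline B\setminus B)\cup N,\qquad Q\setminus\Int Q\subset B\setminus\Int B.$$
Hence the terms and the pieces of a filtration are blocks.

The {\it index map} of the one-point compactification $\overline B/(\overline B\setminus B)$ sends $x$ to $f(x)$ if both points lie in $B$, and to the base point otherwise. The set of $x\in\overline B$ with $f(x)\in B$ is open in $\overline B$ and misses $\overline B\setminus B$. So the index map is continuous, jointly in $x$ and $f$. It induces an endomorphism $\varphi$ of the finitely generated group
$$H(B)=H_*(\overline B,\overline B\setminus B),$$
and $\varphi$ is constant along a homotopy for which $B$ remains a block. The groups $H(N)$, $H(B)$, $H(Q)$ form a long exact sequence commuting with $\varphi$. Therefore a filtration gives an isomorphism
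\begin{equation}\label{pieces}
\det H(B)_\zeta\cong\bigotimes_{\text{pieces }Q}\det H(Q)_\zeta ,
\end{equation}
in which transient pieces can be omitted.

For a homeomorphism $f$ denote by $\Inv B$ the maximal invariant subset of $\overline B$. By the definition of a block it lies in $\Int B$. Thus $(\overline B,\overline B\setminus B)$ is an index pair in the sense of J.~Robbin and D.~Salamon. The index maps of two index pairs for one set are shift equivalent\footnote{Endomorphisms $\varphi,\varphi'$ are shift equivalent if there are maps $\alpha,\beta$ with $\alpha\varphi=\varphi'\alpha$, $\beta\varphi'=\varphi\beta$, $\beta\alpha=\varphi^k$, $\alpha\beta=\varphi'^k$ for some $k$.} (\cite[Theorem~6.3]{RS}, see also~\cite{FR}), which gives the following standard fact.

\begin{st}\label{conley}
If $\Inv B=\emptyset$, then $\varphi$ is nilpotent. If $\Inv B$ is a hyperbolic orbit of period $m$, index $u$ and orientation type $\nu$, then $\varphi$ is shift equivalent to multiplication by $T$ on $\Z[T]/(T^m-\nu)$, placed in degree $u$.
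\end{st}

The next lemma is proved in Section~\ref{graphs}.

\begin{Lemm}\label{blocks}
Let $f$ be a homeomorphism of $M$.

$1)$ Every neighborhood of an isolated invariant set $S$ contains the closure of a block $B$ with $\Inv B=S$.

$2)$ Let $B,B'$ be blocks such that $f|_{\Inv B}$ and $f|_{\Inv B'}$ have the same finite chain recurrent set $P$, and let $\varepsilon>0$. Then $B$ and $B'$ have filtrations with the same non-transient pieces. Each of these pieces lies in the $\varepsilon$-neighborhood of one orbit of $P$, and the other pieces are single simplices. If $B=M$ and $f\in\cH(M)$, then the orbits can be made to appear in the filtration of $M$ in any given admissible order.
\end{Lemm}

\subsection{Elementary blocks}

Call a block {\it $m$-cyclic} if it is divided into parts $B^j$, $j\in\Z/m$, with disjoint closures, such that $f(\overline{B^j})\cap\overline{B^i}=\emptyset$ for $i\neq j+1$. Then $H(B)=\bigoplus H(B^j)$ and $\varphi$ maps $H(B^j)$ to $H(B^{j+1})$. Call such a block {\it elementary} if $\varphi^m(\varphi^{2m}-1)$ is nilpotent on $H(B)$. We define a preferred element of $\det H(B)_\zeta$ for an elementary block.

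Put $\Lambda=\Z[\frac12]$. The differences of $0,1,-1$ are units of $\Lambda$. So $H(B^0;\Lambda)$ is the direct sum of a submodule on which $\varphi^m$ is nilpotent and of two submodules $H^{\pm}$ on which $\varphi^m\mp1$ is nilpotent.

If $\zeta^m=\pm1$, then taking the $\zeta$-component is an isomorphism
\begin{equation}\label{proj}
H^\pm\otimes\CC\to H(B)_\zeta .
\end{equation}
Indeed, on the generalized $\pm1$-eigenspace of $\varphi^m$ the unipotent part of $\varphi$ is a polynomial in $\varphi^m$. Hence the semisimple part $\varphi_s$ permutes the $m$ summands cyclically, and $\varphi_s^m=\pm1$. The projection equals $\frac1m\sum_{j=0}^{m-1}\zeta^{-j}\varphi_s^j$, and so it is bijective on each summand.

For a finitely generated $\Lambda$-module $E$, take the exterior product of a basis of $E/{\rm Tors}\,E$ and divide it by the order of ${\rm Tors}\,E$. This element of $\det(E\otimes\CC)$ generates the determinant of $E$ over $\Lambda$. It is defined up to $\Lambda^*=\pm2^{\Z}\subset U$ and is multiplicative in exact sequences~\cite{KM}. Applying this in each degree of $H^\pm$ and using~(\ref{proj}), we get an element
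$$e_\zeta(B)\in\det H(B)_\zeta\quad\text{modulo }U.$$
If $\zeta^{2m}\neq1$, then $H(B)_\zeta=0$ and we put $e_\zeta(B)=1$. The choice of the initial part $B^0$ is immaterial, because $\varphi$ identifies the modules $H^\pm$ of consecutive parts and its determinant on $H(B)_\zeta$ is a power of $\zeta$. If $\Inv B=\emptyset$, then $e_\zeta(B)=1$ for any cyclic structure.

\begin{Prop}\label{elem}
$1)$ If all pieces $Q$ of a filtration of an $m$-cyclic block $B$ are elementary for the induced cyclic structures, then $B$ is elementary and $e_\zeta(B)=\bigotimes e_\zeta(Q)$.

$2)$ Let a block $Q$ lie in a small neighborhood of a hyperbolic orbit $\Inv Q$ of period $m'$. Then $Q$ is elementary for its natural $m'$-cyclic structure. If $m'=2m$ and the orientation type is $+1$, then $Q$ is also elementary for the $m$-cyclic structure $Q^j\cup Q^{j+m}$, and both structures give the same $e_\zeta(Q)$.

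$3)$ Let $f\in\cH(M)$, and take the filtration of $M$ given by Lemma~\ref{blocks} for small $\varepsilon$ and a given admissible numbering. Then $\tau_\zeta(f)=\bigotimes e_\zeta(Q)$.
\end{Prop}
\begin{demo}
1) By exactness, all terms of the filtration are elementary. Their exact sequences restrict to exact sequences of the modules $H^\pm$, and~(\ref{proj}) is natural. It remains to use multiplicativity.

2) By Statement~\ref{conley} the block is elementary, and the summand of $H(Q;\Lambda)$ on which $\varphi$ is invertible is free of rank $m'$. So its intersection with $H(Q^0;\Lambda)$ is free on one generator $e$. For $\zeta^{m'}=\nu$ we get $e_\zeta(Q)=((e)_\zeta)^{(-1)^u}$. For the $m$-cyclic structure, $H^\pm$ is generated by $\frac12(e\pm\varphi^me)$. If $\zeta^m=\pm1$, this vector has the same $\zeta$-component as $e$.

3) Let $N'\subset N$ be consecutive terms and $Q=N\setminus N'$. The sets $V=\bigcup_kf^{-k}(N)$ and $V'=\bigcup_kf^{-k}(N')$ are the unions of the stable manifolds of the orbits lying in $N$ and in $N'$. The homology groups of $V$, $V'$, $(V,V')$ are the direct limits under $f_*$ of those of $N$, $N'$, $(N,N')$. Hence the inclusions identify~(\ref{pieces}) with~(\ref{detiso}).

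If $Q$ contains $O_j$, they also identify the invertible summand of $H(Q;\Lambda)$ with $H_*(V_j,V_{j-1};\Lambda)$. The forward orbit of a point of $Q\cap W^s_{O_j}$ stays in $Q$. So each part $Q^i$ meets the stable manifold of only one point of $O_j$, namely the point which it contains. Therefore $e$ is mapped to the class of an unstable disk multiplied by a unit of $\Lambda$.
\end{demo}

\begin{Prop}\label{local}
Let $O$ be an orbit of period $m$ of a diffeomorphism $f$, with at most one multiplier on the unit circle. There are arbitrarily small compact neighborhoods $W$ of $O$ such that for every $f'$ close to $f$ the maximal $f'$-invariant set $Y\subset W$ has the following properties:
\begin{enumerate}
\item[$1)$] all chain recurrent points of $f'|_Y$ are periodic, of period $m$ or $2m$;
\item[$2)$] hyperbolic orbits of period $2m$ in $Y$ have orientation type $+1$;
\item[$3)$] if $f'=f$ and $W$ contains no periodic orbit except $O$, then $Y=O$.
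\end{enumerate}
\end{Prop}
\begin{demo}
Take coordinates at $x\in O$ and a norm $|v|=\max(|v^s|,|v^c|,|v^u|)$ adapted to $L=Df^m(x)$. The central subspace is zero, or it is a line on which $L=\pm1$. Let $D$ be a small ball around $x$, and put $W=\bigcup_{j=0}^{m-1}f^j(D)$, $F=f'^m$. The maps $F^{\pm1}-L^{\pm1}$ have small Lipschitz constants on $D$.

Let $v$ be the difference of two distinct points of $Y\cap D$. If $|v|=|v^u|$, then this equality persists under the iterations of $F$ and $|v|$ grows exponentially, which is impossible in $D$. The map $F^{-1}$ excludes $|v|=|v^s|$ in the same way. So $|v|=|v^c|$. Hence the central coordinate embeds $Y\cap D$ in a line, $F$ is monotone on it, and $F^2$ is increasing.

An increasing homeomorphism of a compact subset of a line fixes the extreme points, and a point which it moves is not chain recurrent. This proves 1) and 3). The orientation type of a hyperbolic point of period $2m$ is the sign of $\det(1+DF^2)$. This number is close to $\det(1+L^2)=|\det(1+iL)|^2>0$, which proves 2).
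\end{demo}

\subsection{Chains of blocks}

\begin{Defin}\label{chain}
A chain of blocks for an arc $f_t$ consists of a partition $0=t_0<\dots<t_k=1$, sets $B_0=M,B_1,\dots,B_k,B_{k+1}=M$ and filtrations such that
\begin{enumerate}
\item[$1)$] for $1\leq i\leq k$ and $t\in[t_{i-1},t_i]$ the set $B_i$ is a block for $f_t$ and contains all periodic points of $f_t$;
\item[$2)$] for $0\leq i\leq k$ the blocks $B_i$, $B_{i+1}$ are given filtrations for $f_{t_i}$ with the same non-transient pieces, and all non-zero eigenvalues of $\varphi$ on the homology of the pieces are roots of unity.
\end{enumerate}
\end{Defin}

By~(\ref{pieces}) a chain defines isomorphisms $\Theta_i:\det H(B_i)_\zeta\to\det H(B_{i+1})_\zeta$. Their composition $\Theta_k\cdots\Theta_0$ is an automorphism of the line $\det H_*(M)_\zeta$, that is, multiplication by a number $\rho_\zeta$, defined up to sign. The following key lemma is proved in Section~\ref{keyproof}.

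\begin{Lemm}\label{key}
For every chain of blocks all the numbers $\rho_\zeta$ are roots of unity.
\end{Lemm}

\section{Invariance of the torsion}\label{proof}

{\bf Proof of Theorem~\ref{main}.}
Fix $s\in[0,1]$. By Proposition~\ref{local} every periodic orbit $O$ of $f_s$ is an isolated invariant set. By Lemma~\ref{blocks} there is a block $B_O$ with $\Inv B_O=O$ inside the neighborhood $W$ of that proposition. Take these blocks so small that $B_O$ is $m$-cyclic, where $m$ is the period of $O$, and that $\overline{B_O}\cup f_s(\overline{B_O})$ misses the closures of the other blocks. Their union $B(s)$ is a block, and all these properties hold for $f_t$ with $t$ close to $s$.

Since the periods are bounded, there is an integer $l$ such that the periodic points of every $f_t$ form the set $\Fix f_t^l$. This set depends on $t$ upper semicontinuously, so it lies in $B(s)$ for $t$ close to $s$. By Proposition~\ref{local}, for such $t$ it is exactly the chain recurrent set of $f_t|_{\Inv B(s)}$.

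Choose a partition $0=t_0<\dots<t_k=1$ such that one of the sets $B(s)$ has these properties for all $t\in[t_{i-1},t_i]$, and denote it by $B_i$. We may assume that all periodic orbits of each $f_{t_i}$ are hyperbolic. Put $B_0=B_{k+1}=M$. Apply Lemma~\ref{blocks} to $f_{t_i}$, $B_i$, $B_{i+1}$ with a small $\varepsilon$, using the given numberings for $i=0$ and $i=k$. For each piece $Q$ the set $\Inv Q$ is empty or is one hyperbolic orbit. By Statement~\ref{conley} we obtain a chain of blocks.

Let $1\leq i\leq k$, and consider either of the two filtrations of $B_i$. Each piece lies in one of the blocks $B_O$ forming $B_i$, and the exact sequences split accordingly. An orbit in an $m$-cyclic block $B_O$ has period $m$, or has period $2m$ and orientation type $+1$. By items 1) and 2) of Proposition~\ref{elem}, the blocks $B_O$ are elementary and
$$e_\zeta(B_i):=\bigotimes_Oe_\zeta(B_O)=\bigotimes_Qe_\zeta(Q).$$
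Here $e_\zeta(Q)$ is computed from the natural cyclic structure of $Q$, so it does not depend on the block of which $Q$ is a piece.

The element $e_\zeta(B_i)$ is determined by $\varphi$ and by the cyclic structures of the $B_O$. Hence it is the same for $t_{i-1}$ and for $t_i$. It follows that, modulo $U$,
$$\Theta_0\tau_\zeta(f_0)=e_\zeta(B_1),\quad \Theta_ie_\zeta(B_i)=e_\zeta(B_{i+1})\ \ (0<i<k),\quad \Theta_ke_\zeta(B_k)=\tau_\zeta(f_1),$$
where the first and the last equalities use item 3) of Proposition~\ref{elem}. Thus $\tau_\zeta(f_1)=\rho_\zeta\tau_\zeta(f_0)$, and $\rho_\zeta\in U$ by Lemma~\ref{key}. \hfill$\diamond$

\medskip
{\bf Proof of Corollary~\ref{gen}.}
Near a Hopf bifurcation of a generic arc the rotation number on the invariant circles takes all values in an interval. So the periods are unbounded there, and some chain recurrent sets are infinite.

1) Suppose that the periods on a generic arc all divide $l$. Then there are no Hopf bifurcations. Hyperbolic points, non-degenerate saddle-nodes and flips are isolated in $\Fix f_t^l$, so this set is finite. The pairs $(x,t)$ with $x$ a non-hyperbolic periodic point of $f_t$ form a compact set, which is discrete because the unfoldings are generic. Hence the arc is tame, which contradicts Theorem~\ref{main}.

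2) Suppose that there are finitely many bifurcation values. The set of periods is constant on each complementary interval, and it is finite on the first one. Let it be finite on the interval to the left of a bifurcation value $b$. All periodic orbits of $f_b$ except at most one are hyperbolic and continue to the left. So the periods of $f_b$ are bounded.

Let $m$ be a period on the interval to the right of $b$. As $t\to b$, orbits of period $m$ accumulate on a periodic orbit of $f_b$. Its period is $m$ or $m/2$: this follows from Proposition~\ref{local}, or from the implicit function theorem in the case of a Hopf orbit. So the periods are bounded to the right of $b$ too. By induction they are bounded on the whole arc, which contradicts 1).

3) If all chain recurrent sets are finite, then there are no Hopf bifurcations. By upper semicontinuity of the chain recurrent set and Proposition~\ref{local}, the periods are locally bounded in $t$. This again contradicts 1).

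Finally, if the periods are bounded near each point of some arc joining $f_0$ and $f_1$, then they are bounded in a neighborhood of this arc. The neighborhood contains a generic arc with the same ends, which contradicts 1). \hfill$\diamond$

\section{Proof of Auxiliary Facts}\label{facts}

\subsection{Construction of Blocks and Filtrations}\label{graphs}

Here we prove Lemma~\ref{blocks} by the graph method of computational Conley theory (compare~\cite{KMV}).

Take a subdivision of small mesh $\eta$. Draw an arrow from a simplex $\sigma$ to a simplex $\sigma'$ if $\sigma'$ is a proper face of $\sigma$, or if $f(\overline\sigma)\cap\overline{\sigma'}\neq\emptyset$. A run of arrows of the first kind is finite and stays in one closed simplex. So, choosing a point of $\overline\sigma\cap f^{-1}(\overline{\sigma'})$ for each arrow of the second kind, we turn a path in the graph into an $\eta$-pseudo-orbit which follows it.

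1) Let $W$ be a compact neighborhood of $S$ whose maximal invariant subset is $S$. Let $B$ be the union of the simplices lying on bi-infinite paths contained in $W$. Limits of bi-infinite $\eta$-pseudo-orbits in $W$ are orbits in $W$. Hence for small $\eta$ the set $B$ contains $S$, and $\overline B$ lies in a prescribed neighborhood of $S$. If $\sigma\to\sigma'\to\sigma''$ and $\sigma,\sigma''\subset B$, then $\sigma'$ is close to $S$, so it lies in $W$ and therefore in $B$.

This property implies that $B$ is a block. Indeed, a simplex $\sigma'\subset\overline B\setminus B$ receives an arrow from $B$, so it sends no arrow to $B$. This gives local closedness and the first condition. A simplex of $B\setminus\Int B$ is a face of some $\sigma'\not\subset B$. Then $\sigma'$ receives no arrow from $B$, which gives the second condition.

2) Restrict the graph to $B$ and consider its strongly connected components. Order them so that no arrow leads from an earlier component to a later one. The unions of initial segments are relatively closed and trapping. So we get a filtration whose pieces are the components. A component without a closed path is a single transient simplex.

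A Hausdorff limit, as $\eta\to0$, of closed $\eta$-pseudo-orbits in $\overline B$ is a compact invariant set on which $f$ is chain transitive. It lies in $P$, and so it is one orbit. Hence for small $\eta$ every closed path in $B$ or in $B'$ lies in a prescribed neighborhood of one orbit of $P$. Such neighborhoods can be taken inside $B\cap B'$. So $B$ and $B'$ have the same closed paths, and the same components containing closed paths.

Finally, let $B=M$ and let the numbering be admissible. For small $\eta$ a pseudo-orbit starting near $O_j$ stays in the set $N$ from the definition of admissibility. So no path leads from the component of $O_j$ to that of $O_i$ with $i>j$. Thus the prescribed order of these components is compatible with the partial order given by paths, and the two orders have a common linear extension. \hfill$\diamond$

\subsection{The Gyration Cocycle}

Fix an odd prime $p$ and a power $q>1$ of $p$. For non-negative matrices the construction below, its polynomial form and the identity~(\ref{tri}) are due to Kim, Roush and Wagoner~\cite{KRW}. Since $q$ is odd, their sign terms are not needed, and we give a short independent account.

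A non-negative integer square matrix $A$ with a linearly ordered index set defines a graph with $A_{ij}$ edges from $i$ to $j$. Order the edges by the initial vertex, then by the terminal vertex, and parallel edges arbitrarily. Let $X(A)$ be the set of closed edge paths $(x_1,\dots,x_q)$ whose least period under the cyclic shift $\sh$ is $q$. Mark the lexicographically least path in each $\sh$-orbit.

A bijection $\psi:X(A)\to X(A')$ commuting with $\sh$ takes a marked path $x$ to $\sh^{a(x)}x'$, where $x'$ is marked. Its {\it gyration number} is
$$\gy(\psi)=\sum_{x\text{ marked}}a(x)\in\Z/q.$$
It is additive under composition. Permutations of parallel edges form a group generated by involutions, and $q$ is odd, so they have gyration number zero. Hence $\gy(\psi)$ does not depend on the order of parallel edges.

Let $R,S$ be non-negative integer matrices of sizes $I\times J$ and $J\times I$. An edge of $RS$ is an edge of $R$ followed by an edge of $S$. Denote by $\gamma(R,S)$ the gyration number of the bijection
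$$\psi:X(RS)\to X(SR),\qquad (x_1y_1,\dots,x_qy_q)\mapsto(y_1x_2,\dots,y_qx_1).$$

\begin{Prop}\label{cocycle}
The function $\gamma$ extends continuously to matrices over the ring $\Z_p$ of $p$-adic integers, and has the following properties.

$1)$ $\gamma(R,S)=\sum_wP_w$, where $w=(i_1,j_1,\dots,i_q,j_q)$ runs over all words of indices. Here $P_w$ is a function of the $2q$ entries $R_{i_1j_1},S_{j_1i_2},\dots,S_{j_qi_1}$. It vanishes when one of these entries vanishes, and it is determined by the relative order of the indices in $w$.

$2)$ Whenever the products are defined,
\begin{equation}\label{tri}
\gamma(RR',S)=\gamma(R,R'S)+\gamma(R',SR).
\end{equation}

$3)$ For $1\times1$ matrices, $\gamma(R,S)=S^q\,(R^q-R^{q/p})/q$.
\end{Prop}
\begin{demo}
Label the parallel edges of $R$ and of $S$ by $1,2,\dots$, and order parallel edges of $RS$ and $SR$ by the middle index and then by the two labels. A closed path is a word $w$ with $2q$ labels. Its least period, the property of being marked and the number $a(x)$ depend only on the relative order of the indices and of the labels on mutually parallel edges. For a given $w$, the number of labelings with a given relative order is a product of binomial coefficients $\binom{R_{ij}}{c}$ and $\binom{S_{ji}}{c}$ with $c\geq1$, one for each entry occurring in $w$. This proves 1). Binomial coefficients are continuous maps $\Z_p\to\Z_p$, so we get the extension.

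By density it suffices to prove 2) and 3) for non-negative integers. The bijection defining the left side of~(\ref{tri}) is the composition of the two bijections on the right, which gives 2).

In 3), identify both $X(RS)$ and $X(SR)$ with the set of pairs $(x,y)$ of words of length $q$ in alphabets of $R$ and $S$ letters, whose least periods $\alpha,\beta$ satisfy $\max(\alpha,\beta)=q$. Then $\psi(x,y)=(\sh x,y)$. The pairs $(\sh^ix,\sh^jy)$ form $\alpha\beta/q$ orbits, which $\psi$ permutes cyclically. If $\alpha=q$, there are $\beta$ orbits and $\psi^\beta=\sh^\beta$ on them, so they contribute $\beta$. If $\alpha<q$, there are $\alpha$ orbits and $\psi^\alpha$ is the identity, so they contribute $0$. There are $(R^q-R^{q/p})/q$ orbits of words $x$ with $\alpha=q$, and the sum of $\beta$ over all orbits of words $y$ is $S^q$.
\end{demo}

\subsection{A Determinant for Modules with an Endomorphism}

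Fix also an integer $r\geq1$. In this subsection a {\it module} is a finitely generated free $\Z_p$-module $E$ with an endomorphism $A$, and maps of modules commute with $A$. Let $b$ and $b'=bg$ be ordered bases, and let $A_b$ be the matrix of $A$ in the basis $b$. Put
$$[b'/b]=\gamma(g,g^{-1}A_b^r)\in\Z/q.$$
This symbol has two properties of the logarithm of a determinant.
\begin{enumerate}
\item[(a)] $[b''/b]=[b''/b']+[b'/b]$. For $b''=b'g'$ this is~(\ref{tri}) with $R=g$, $R'=g'$, $S=(gg')^{-1}A_b^r$.
\item[(b)] Let an invariant submodule $E'$ be spanned by a part of $b$ and by a part of $b'$, standing in any positions. Then $[b'/b]$ is the sum of the symbols of the induced ordered bases of $E'$ and of $E/E'$. Indeed, both matrices are block triangular, so a word with $P_w\neq0$ stays in one diagonal block.
\end{enumerate}

Let $\cT(E)$ be the set of expressions $\langle b\rangle+a$, $a\in\Z/q$, with the identification $\langle b'\rangle=\langle b\rangle+[b'/b]$. By (a) it is a $\Z/q$-torsor\footnote{A torsor is a set with a free transitive action of the group. Torsors over an abelian group can be added and subtracted, as lines can be multiplied and inverted.}. By (b), concatenation of bases gives an isomorphism $\cT(E)\cong\cT(E')+\cT(E'')$ for every short exact sequence of modules. For a graded module put $\cT(H)=\sum(-1)^j\cT(H_j)$. The kernels in a long exact sequence of modules are free, so such a sequence gives an isomorphism $\cT(H)\cong\cT(H')+\cT(H'')$.

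Let $(C,d)$ be a finite complex of modules with bases $c_j$ and with free homology. Choose bases $b_j$ of the boundaries and $y_j$ of the homology. Their lifts form a basis $b_jy_jb_{j-1}$ of $C_j$. By (a) and (b) the element
$$\kappa(C,A)=\sum_j(-1)^j\big(\langle y_j\rangle+[c_j/b_jy_jb_{j-1}]\big)\in\cT(H(C))$$
does not depend on the choices. The first item below follows J.~Milnor's argument for the usual torsion~\cite[Theorem~3.2]{Mi}.

\begin{Prop}\label{kappa}
$1)$ Let an invariant subcomplex $C'$ be spanned by a part of the basis, put $C''=C/C'$, and let all three complexes have free homology. Then $\kappa(C)=\kappa(C')+\kappa(C'')$ under the isomorphism given by the long exact sequence.

$2)$ Let $A'-A=dh+hd$, where $h$ is any $\Z_p$-linear map of degree one. Then
$$\kappa(C,A')-\kappa(C,A)=-\sum_j(-1)^j\gamma(g_j,g_j^{-1}\Phi_j^r),$$
where $g_j=\begin{pmatrix}1&0\\-d&1\end{pmatrix}$ and $\Phi_j=\begin{pmatrix}A'&h\\0&A\end{pmatrix}$ act on $C_j\oplus C_{j-1}$.
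\end{Prop}
\begin{demo}
1) Choose bases $x'_j,x_j,x''_j$ of the kernels of the maps leaving $H'_j,H_j,H''_j$ in the long exact sequence. They give bases $x'_jx_j$, $x_jx''_j$, $x''_jx'_{j-1}$ of these three modules, and the resulting elements correspond under $\cT(H)\cong\cT(H')+\cT(H'')$. Choose bases $b'_j,b''_j$ of the boundaries of $C',C''$. Then $b'_jx'_jb''_j$ lifts to a basis of the boundaries of $C$. The two sides of the equality are computed from the bases
$$(b'_jx'_jb''_j)(x_jx''_j)(b'_{j-1}x'_{j-1}b''_{j-1})\quad\text{and}\quad(b'_jx'_jx_jb'_{j-1})(b''_jx''_jx'_{j-1}b''_{j-1})$$
of $C_j$. We can use the same lifts in both, with $b'_jx'_jx_jb'_{j-1}$ lying in $C'_j$. These bases induce the same ordered bases of $C'_j$ and $C''_j$, so the claim follows from (b).

2) Consider the acyclic complex $C_j\oplus C_{j-1}$ with the differential $(x,y)\mapsto(dx+y,-dy)$. The map $\Phi$ is its endomorphism. It has the subcomplex $(C,A')$, the quotient is $(C,A)$ with shifted degrees and the differential $-d$, and the connecting map is the identity. The sign of $d$ does not affect $\kappa$, because $[-b/b]=[b/(-b)]$ and $q$ is odd. By 1) the invariant $\kappa$ of this acyclic complex equals $\kappa(C,A')-\kappa(C,A)$. On the other hand, its boundaries have the basis $(\sigma,-d\sigma)$, $\sigma\in c_j$, with the lifts $(0,\sigma)$. The transition matrix to the resulting basis is $g_j$, which gives the formula.
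\end{demo}

Call a module {\it split} if $A^p-A$ is nilpotent. The equation $\lambda^p=\lambda$ has $p$ roots in $\Z_p$, and they are distinct modulo $p$. So a split module is the direct sum of its generalized eigenmodules $E_\lambda$. Call a basis $b$ {\it triangular} if $A_b$ is upper triangular. For such a basis let $\omega_\lambda(b)$ be the exterior product of the $E_\lambda$-components of the vectors with diagonal entry $\lambda$. It generates $\det E_\lambda$. Define a homomorphism
$$\ell:\Z_p^*\to\Z_p,\qquad \ell(u)=\tfrac1p\log(u^{p-1}).$$
Its kernel consists of the roots of unity.

\begin{Prop}\label{split}
For triangular bases of a split module,
$$[b'/b]=\sum_\lambda\lambda^r\,\ell\big(\omega_\lambda(b')/\omega_\lambda(b)\big)\pmod q .$$
\end{Prop}
\begin{demo}
Let the rank be one, $A=\lambda$ and $b'=ub$. By item 3) of Proposition~\ref{cocycle},
$$[b'/b]=\lambda^{rq}\,\frac{1-u^{-(p-1)q/p}}{q}=\lambda^r\,\frac{1-\exp(-q\,\ell(u))}{q}\equiv\lambda^r\ell(u)\pmod q .$$
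If $A=\lambda$ is a scalar, then $g\mapsto[bg/b]$ is a homomorphism by (a). By (b) it equals $\lambda^r\ell(\det g)$ on upper and on lower triangular matrices, and these generate the general linear group over $\Z_p$.

In general, call a basis {\it standard} if it is a concatenation, in any order, of bases of the $E_\lambda$ adapted to the flags of direct summands $\ker(A-\lambda)^j$. For two standard bases, (b) reduces the formula to the scalar case. The first vector $v$ of a triangular basis $b$ is a primitive eigenvector, so it begins some standard basis $\tilde b$. For the pair $b,\tilde b$ the formula follows from (b) by induction on the rank, applied to $E/\Z_pv$. Since both sides satisfy (a), the formula holds for all pairs.
\end{demo}

Thus to every family $\omega=(\omega_\lambda)_{\lambda\neq0}$ of generators of the modules $\det E_\lambda$ we can assign an element $\langle\omega\rangle\in\cT(E)$ so that $\langle\omega(b)\rangle=\langle b\rangle$ for triangular $b$ and
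\begin{equation}\label{scale}
\langle(u_\lambda\omega_\lambda)\rangle=\langle\omega\rangle+\sum_{\lambda\neq0}\lambda^r\ell(u_\lambda).
\end{equation}
A concatenation of triangular bases of a submodule and of the quotient is triangular. Therefore this assignment commutes with the isomorphisms given by short, and hence by long, exact sequences.

\subsection{Localization at Periodic Points}\label{keyproof}

{\bf Proof of Lemma~\ref{key}.}

{\it Step 1. The choice of the prime.} Consider the finitely many terms and pieces of all filtrations of the chain. By exactness there is $\mu$ such that all non-zero eigenvalues of $\varphi$ on their homology are $\mu$-th roots of unity. Only the case $\zeta^\mu=1$ needs a proof, and then $\rho_\zeta\in\mathbb{Q}(e^{2\pi i/\mu})$.

By Dirichlet's theorem there is an odd prime $p\equiv1\pmod\mu$ such that none of these homology groups has $p$-torsion. With coefficients in $\Z_p$ they are split modules. Embed $\mathbb{Q}(e^{2\pi i/\mu})$ in $\mathbb{Q}_p$. The isomorphisms $\Theta_i$ are then defined over $\Z_p$, so $\rho_\zeta\in\Z_p^*$.

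Fix a power $q$ of $p$ and $r\geq1$. If the endomorphism of a module is zero, then all symbols $[b'/b]$ vanish and the torsor is canonically trivial. So we can omit transient pieces, and the chain defines isomorphisms
$$\widehat\Theta_i:\cT(H(B_i))\to\cT(H(B_{i+1})).$$
By~(\ref{scale}), the composition $\widehat\Theta_k\cdots\widehat\Theta_0$ is the translation of $\cT(H_*(M))$ by $\sum_\zeta\zeta^r\ell(\rho_\zeta)$. We will show that it has a fixed point.

{\it Step 2. Simplicial approximation.} Take a fine subdivision $K$ of $M$ and a fine partition $\mathcal I$ of $[0,1]$ containing all $t_i$. Their fineness will depend on $q$ and $r$. Let $G:[0,1]\times M\to K$ be a simplicial approximation of $(t,x)\mapsto f_t(x)$, defined on a subdivision of the cell complex $\mathcal I\times K$. The map $G$ is cellular. It gives chain maps $A_s$, $s\in\mathcal I$, of $C_*(K;\Z_p)$, and a chain homotopy $h$ between $A_s$ and $A_{s'}$ for consecutive $s<s'$. The chains $A_s\sigma$, $A_{s'}\sigma$ and $h\sigma$ lie in a neighborhood of $f_s(\sigma)$ whose size tends to zero with the meshes of $K$ and $\mathcal I$.

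If $K$ is fine, then all blocks, transient pieces and filtrations remain such along the linear homotopy from $f_t$ to $G(t,\cdot)$. The index maps of $G$ are cellular too. Hence for each block $Q$ the complex $C_*(\overline Q,\overline Q\setminus Q)$, whose basis consists of the simplices of $Q$, carries an endomorphism inducing $\varphi$. The matrices of the differential and of this endomorphism are the submatrices of $d$ and $A_s$ on the simplices of $Q$. For $s,s'\in[t_{i-1},t_i]$ the submatrix of $h$ on $B_i$ is a chain homotopy between those of $A_s$ and $A_{s'}$.

Orient and order the simplices of $K$ once and for all. We obtain elements $\kappa_s(Q)\in\cT(H(Q))$. For a transient piece the endomorphism of the complex is zero, so $\kappa_s(Q)$ is the canonical point. By item 1) of Proposition~\ref{kappa}, applied to the two filtrations at $t_i$,
\begin{equation}\label{jump}
\widehat\Theta_i\,\kappa_{t_i}(B_i)=\kappa_{t_i}(B_{i+1}),\qquad 0\leq i\leq k.
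\end{equation}

{\it Step 3. Localization.} We claim that if $K$ and $\mathcal I$ are fine enough, then for consecutive $s<s'$ in $[t_{i-1},t_i]$
\begin{equation}\label{loc}
\kappa_{s'}(B_i)-\kappa_s(B_i)=\kappa_{s'}(M)-\kappa_s(M)\quad\text{in }\Z/q .
\end{equation}
Express both sides by item 2) of Proposition~\ref{kappa}, and expand each $\gamma$ into the sum of the terms $P_w$. For $M$, every entry of $g_j$ or of $g_j^{-1}\Phi_j^r$ is a sum, over sequences of simplices, of products of entries of $1,\pm d,A_s,A_{s'},h$. The same entry for $B_i$ is obtained by keeping the sequences which lie in $B_i$. Call a sequence {\it active} if its product is non-zero. A word $w$ can contribute to either side of~(\ref{loc}) only if each of its $2q$ entries has an active sequence.

Take such a word and choose any active sequence for each of its entries. These sequences join into a cyclic sequence of simplices. In it $qr$ steps lead from a simplex $\sigma$ to a simplex near $f_s(\sigma)$, and the other $2q$ steps lead from $\sigma$ to itself or to its face. So it follows a closed pseudo-orbit of $f_s$ of length $qr$, whose jumps tend to zero with the meshes. By compactness, for small meshes all such pseudo-orbits lie in a prescribed neighborhood of the set
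$$\bigcup_{t\in[t_{i-1},t_i]}\Fix f_t^{qr}.$$
By item 1) of Definition~\ref{chain} this is a compact subset of $\Int B_i$. Thus all active sequences of all entries of $w$ lie in $B_i$, and $P_w$ has the same value for $B_i$ and for $M$. This proves~(\ref{loc}).

{\it Step 4. Conclusion.} Put $\delta_i=\kappa_{t_i}(M)-\kappa_0(M)\in\Z/q$. By~(\ref{jump}), (\ref{loc}) and induction on $i$,
$$\widehat\Theta_i\cdots\widehat\Theta_0\,\kappa_0(M)=\kappa_{t_i}(B_{i+1})-\delta_i .$$
For $i=k$ the right side is $\kappa_0(M)$. So the translation of Step 1 has a fixed point, that is,
$$\sum_{\zeta^\mu=1}\zeta^r\,\ell(\rho_\zeta)\equiv0\pmod q .$$
The left side does not depend on $q$, so it is zero in $\Z_p$. Taking $r=1,\dots,\mu$ we get a linear system with a non-zero Vandermonde determinant. Hence $\ell(\rho_\zeta)=0$, and $\rho_\zeta$ is a root of unity. \hfill$\diamond$

\section{Diffeomorphisms with different torsions}\label{ex}

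Suppose that the indices do not decrease along an admissible numbering and that there are no heteroclinic intersections between points of equal index. Then the groups $\bigoplus_{u_j=u}\Z[T]e_j$ form the usual Morse complex $C$, and~(\ref{detiso}) is the isomorphism $\det C_\zeta\cong\det H(C)_\zeta$. In particular, a pair of generators in degrees $u+1$ and $u$ with $\partial e'=ce$, $c\neq0$, contributes the factor $c^{(-1)^{u+1}}$. The same applies to any set $V_j$ in place of $M$.

\medskip
{\bf Proof of Theorem~\ref{real}.}
Let $\omega$ be a sink of $f$ of period $k$, and let $V$ be the basin of its orbit. Take a small closed ball $D\subset W^s_\omega$ around $\omega$ with $f^k(D)\subset\Int D$. Let $g:D\to\Int D$ be a smooth embedding with the same effect on the orientation as $f^k$. By the disk theorem~\cite{Pa} there is a diffeomorphism $\chi$, isotopic to the identity with support in $\Int D$, such that $\chi f^k|_D=g$. Put $f'=\chi f$. Then $f'^k|_D=g$, every $f'$-orbit in $V$ enters $D$, and $f'=f$ near $M\setminus V$.

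Identify $D$ with the ball of radius $2$ in $\CC\times\mathbb{R}^{n-2}$ and consider the vector field
\begin{equation}\label{field}
\dot z=z\,(1-|z|^2-i\operatorname{Im}z^m),\qquad \dot y=-y .
\end{equation}
It points inward on $\partial D$. Its chain recurrent set consists of the origin, which has index $2$, and of $m$ sinks and $m$ saddles of index $1$ alternating on the unit circle. Let $g$ be the composition of its time-one map with $(z,y)\mapsto(e^{2\pi ia/m}z,Sy)$, where $S\in O(n-2)$ is chosen to match the orientation. The two maps commute. So $f'\in\cH(M)$, and in $V$ it has three periodic orbits, of indices $0,1,2$, periods $km,km,k$ and orientation type $+1$.

Number the orbits of $f$ starting with that of $\omega$. For $f'$ put the three new orbits first and keep the order of the others. From $V$ on, the sets $V_j$ are the same for both diffeomorphisms, and $\chi$ acts trivially on their absolute and relative homology. Hence the ratio of the torsions is computed in $\det H_*(V)_\zeta$.

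The unstable manifolds of $g$ form the cell decomposition of an $m$-gon. If $ab\equiv1\pmod m$, then the Morse complex of $f'|_V$ is
$$\partial e^1=(T^{kb}-1)e^0,\qquad \partial e^2=(1+T^k+\dots+T^{k(m-1)})e^1,$$
and $e^0$ is homologous in $V$ to $\omega$. Therefore
\begin{equation}\label{ratio}
\frac{\tau_\zeta(f')}{\tau_\zeta(f)}=
\begin{cases}
m,&\zeta^k=1,\\
(\zeta^{kb}-1)^{-1},&\zeta^{km}=1,\ \zeta^k\neq1,\\
1,&\text{otherwise.}
\end{cases}
\end{equation}

The map $S$ is not available when $n=2$ and $f^k$ reverses the orientation of $D$. In this case we first insert in the same way the time-one map of $\dot x=x-x^3$, $\dot y=-y$, composed with $(x,y)\mapsto(-x,y)$. Its complex is $\partial e^1=(T^k-1)e^0$ with $T^ke^1=-e^1$, so the torsions change only by elements of $U$. The new sink has period $2k$ and an orientation preserving return map, and we apply the construction to it.

Let $f_{a/m}$ be a Kupka-Smale diffeomorphism close to $f'$. It belongs to $\cH(M)$, so it is Morse-Smale. A short arc joining it to $f'$ is tame, so it has the same torsions.

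By~(\ref{ratio}) with $\zeta=1$, the torsions distinguish $f_{a/m}$ from $f$ and determine the odd number $m$. Suppose that $a/m$ and $a'/m$ give equal torsions, and take $\zeta$ with $\zeta^k=e^{2\pi i/m}$. Then the algebraic unit $(\zeta^{kb}-1)/(\zeta^{kb'}-1)$ belongs to $U$, so it is a root of unity. Comparing absolute values we get $b'\equiv\pm b\pmod m$, and hence $a'=a$. The last assertion of the theorem follows from Corollary~\ref{gen}. \hfill$\diamond$

\medskip
If the term $1$ in~(\ref{field}) is replaced by a parameter decreasing to $-1$, then the circle shrinks to the origin in one bifurcation, with multipliers $e^{\pm2\pi ia/m}$. The periods stay bounded and the torsion changes. So the condition on multipliers in Theorem~\ref{main} cannot be dropped.

\medskip
{\bf Proof of Theorem~\ref{sphere}.}
1) By~\cite[Sections~1 and~4.2]{GGPM}, all saddles of $f\in G(S^n)$ have index $1$ or $n-1$, and the sinks together with the one-dimensional unstable manifolds form a tree $A_f$. Likewise the sources and the one-dimensional stable manifolds form a tree $R_f$. Since $n\geq4$, the Morse complex is the direct sum of the chain complex of $A_f$, in degrees $0$ and $1$, and the cochain complex of $R_f$, in degrees $n$ and $n-1$.

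Unless a tree is a point or one edge with interchanged ends, we can remove an orbit of leaves together with their edges and get an invariant subtree. These leaves and edges have the same period and orientation type $+1$, and the differential between their generators is $\pm T^i$. So they contribute a root of unity. A single vertex contributes $1$. An edge with interchanged ends contributes a power of $2$ up to sign, both for chains and for cochains. Thus $\tau_\zeta(f)=1$. The rest follows from~(\ref{ratio}) and Corollary~\ref{gen}.

2) Let $R$ have order $m$ and rotation angles $2\pi a_j/m$, $j=1,\dots,d$, and let $a_jb_j\equiv1\pmod m$. The Morse complex of $R\xi$ is the based complex over $\Z[T]/(T^m-1)$ of a handle decomposition of the lens space. By~\cite[Sections~9 and~12]{Mi} it is simple homotopy equivalent to the complex with one generator in each degree $0,\dots,2d-1$ and
$$\partial e^{2j-1}=(T^{b_j}-1)e^{2j-2},\qquad \partial e^{2j}=(1+T+\dots+T^{m-1})e^{2j-1}.$$
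The fundamental class of the sphere is $(1+T+\dots+T^{m-1})e^{2d-1}$. Hence
$$\tau_1(R\xi)=m^d,\qquad \tau_\zeta(R\xi)=\prod_{j=1}^d(\zeta^{b_j}-1)^{-1}\quad\text{for }\zeta^m=1,\ \zeta\neq1 .$$
By Theorem~\ref{main} and the first formula, $R$ and $R'$ have the same order. By the second formula, the algebraic unit $\prod_j(\zeta^{b_j}-1)/(\zeta^{b'_j}-1)$ belongs to $U$, so it has absolute value one for every $m$-th root of unity $\zeta\neq1$. By the independence lemma of W.~Franz (\cite{Fr}, see~\cite[Section~12]{Mi}), this is possible only if the residues $b_j$ and $b'_j$ coincide up to order and signs. So $R$ and $R'$ have the same eigenvalues and are conjugate in $O(2d)$. \hfill$\diamond$

\end{document}
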